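\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\tr}{\operatorname{tr}}

\title{Double solids, conic bundles and quantum connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which smooth complex Fano threefolds are birational to conic bundles. The answer depends only on the deformation family, and it is negative for exactly eight of the $105$ families. In particular, no smooth quartic double solid, no smooth Fano threefold $V_{10}$, and no smooth intersection of a quadric and a cubic in $\PP^5$ is birational to a conic bundle. The obstruction comes from the quantum connection. In mirror terms, it is carried by the central fiber of the Landau--Ginzburg model.
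\end{abstract}

\maketitle

\section{Introduction}

This paper decides, for every smooth Fano threefold, whether it is birational to a conic bundle. By this we mean that it has a dominant rational map to a surface whose general fiber is a rational curve. In classical language, it carries a congruence of rational curves of order one. The absence of such a congruence is a strong form of non-rationality: cubic threefolds and the Artin--Mumford double solid \cite{AM} are non-rational, and yet they have one.

Our starting point is the proposal of Iliev, Katzarkov and Przyjalkowski \cite{IKP} to study double solids, $V_{10}$ and conic bundles through the monodromy of their Landau--Ginzburg models. The theory of atoms \cite{KKPY}, which rests on Iritani's blowup formula \cite{Ir}, has turned this monodromy into a birational invariant. It has led to the non-rationality of all smooth ordinary $V_{10}$ in \cite{CCKKM}, and to the proof of Shokurov's rationality criterion for conic bundles in \cite{CKPZ}. Here we use it to obstruct all conic bundle structures at once.

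Denote by $V_k$ a smooth Fano threefold of Picard rank one, index one and anticanonical degree $k$. Denote by $B_k$ one of Picard rank one, index two and anticanonical degree $8k$. So $V_2$ is a sextic double solid, $V_4$ is a quartic or a double quadric, $V_6$ is an intersection of a quadric and a cubic, $V_{10}$ is a Gushel--Mukai threefold, $B_1$ is a double Veronese cone, and $B_2$ is a quartic double solid.

\begin{theorem}\label{main}
A smooth Fano threefold is not birational to a conic bundle if and only if it is one of
$$
V_2,\quad V_4,\quad V_6,\quad V_{10},\quad B_1,\quad B_2,
$$
or the blowup of $B_1$ or $B_2$ in the intersection of two half-anticanonical divisors.
\end{theorem}

No generality assumption is made. The cases known before come from the method of maximal singularities: $V_2$ and $V_4$ \cite{IM,Is}, a general $V_6$ \cite{IPu}, and $B_1$ \cite{Gr}. To our knowledge the statement is new for $B_2$, for $V_{10}$, and for special $V_6$. The threefolds $B_2$ and $V_{10}$ are unirational and are not birationally rigid, and we know of no classification of their Mori fiber structures.

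\begin{corollary}\label{cor}
(1) A double covering of $\PP^3$ branched in a reduced quartic surface is birational to a conic bundle if and only if the quartic is singular.

(2) A Mori fiber space birational to $B_2$, $V_6$ or $V_{10}$ is either a Fano threefold or a fibration into del Pezzo surfaces of degree at most $3$.
\end{corollary}

The proof has two deep inputs: the blowup formula of \cite{Ir}, and the multiple eigenvalue found by Cavenaghi, Katzarkov, Pomerleano and Zhang \cite{CKPZ} in the quantum cohomology of a conic bundle. Granting these, $B_2$ and $V_{10}$ are treated quickly. They have an eigenvalue that cannot come from a curve. Its odd part is too large for a conic bundle with small discriminant, and its even part is too small for any other conic bundle. For $V_6$ such counting fails, because a conic bundle with a plane octic discriminant gives exactly the same ranks. We separate the two by an integrality property of conic bundles over the plane, Proposition~\ref{integral}.

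The use of exponents of the quantum connection as birational invariants is due to \cite{KKPY,Cai,CCKKM}. The persistence of a single Jordan block under deformation is also known, see \cite{DH}, \cite{CCKKM} and \cite[\S4.3.4]{CKK}. We encode the exponents in one number, which behaves well under specialization, and prove all the properties of it that we need.

Section 2 sorts conic bundles into three kinds. Section 3 constructs the invariant. It is computed for Fano threefolds in Section 4 and constrained for conic bundles in Section 5. Section 6 completes the proofs.

\medskip

We work over $\CC$. The symbols $\rho$ and $b_i$ stand for the Picard rank and the Betti numbers.

\section{Three kinds of conic bundles}

\subsection{Standard conic bundles}\label{standard}
A conic bundle $Y\to S$ is \emph{standard} if it is flat, $Y$ and $S$ are smooth and projective, and $\rho(Y/S)=1$. We use the following facts, see \cite{AM}, \cite{Sa} and \cite[\S3]{Pr}.

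\begin{enumerate}
\item[(a)] Every conic bundle is birational to a standard one.
\item[(b)] The discriminant $\Delta\subset S$ of a standard conic bundle is a nodal curve. The fibers are pairs of lines over its smooth points and double lines over its nodes. The lines define a connected double covering of the normalization of each component of $\Delta$, branched exactly over the nodes of $\Delta$.
\item[(c)] If $S$ is rational, every nodal curve with coverings as in (b) comes from a standard conic bundle, and these coverings determine the generic fiber.
\end{enumerate}

Suppose that $S=\PP^2$ and $\deg\Delta=d$. By (b), the topological Euler characteristic of $Y$ is $6+\chi(\Delta\setminus\operatorname{Sing}\Delta)=6-d(d-3)$. Since $b_1(Y)=0$ and $b_2(Y)=2$, we get
\begin{equation}\label{b3}
b_3(Y)=d(d-3).
\end{equation}

\subsection{Minimal models of the base}
The next reduction goes back to Shokurov and Iskovskikh, see \cite{Pr} and \cite[\S4]{CKPZ}.

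\begin{lemma}\label{three}
Let $X$ be a rationally connected threefold birational to a conic bundle. Then one of the following holds.
\begin{enumerate}
\item[(i)] $X$ is rational.
\item[(ii)] $X$ is birational to a standard conic bundle $Y\to\PP^2$ with $b_3(Y)\le 10$.
\item[(iii)] $X$ is birational to a standard conic bundle $Y\to S$ with $S$ rational and $2K_S+\Delta$ nef.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a standard model $Y\to S$ with $\rho(S)$ minimal. The surface $S$ is rationally connected, hence rational. Suppose that $2K_S+\Delta$ is not nef. Then the klt pair $(S,\frac12\Delta)$ has a negative extremal ray.

Assume that the ray is spanned by an irreducible curve $C$ with $C^2<0$. If $C\not\subset\Delta$, then $K_S\cdot C<0$, so $C$ is a $(-1)$-curve and $\Delta\cdot C\le1$. If $C\subset\Delta$, then
$$
(K_S+\Delta)\cdot C=2p_a(C)-2+(\Delta-C)\cdot C\ge0,
$$
because a connected double covering of $\PP^1$ has at least two branch points. So again $K_S\cdot C<0$ and $C$ is a $(-1)$-curve. Now $(2K_S+\Delta)\cdot C<0$ forces $(\Delta-C)\cdot C=2$.

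Contract $C$. In the first case the curve $\Delta$ is unchanged. In the second case its image acquires a node, and the coverings are branched there on both branches. By (c) there is a standard model over the contracted surface, contrary to the choice of $S$.

Hence either $S=\PP^2$ and $d\le5$, which gives (ii) by \eqref{b3}, or $S$ is ruled over $\PP^1$ with fiber $F$ and $\Delta\cdot F\le3$. In the latter case the generic fiber of $Y\to\PP^1$ is a geometrically rational surface with $K^2=8-\Delta\cdot F\ge5$. It has a point over $\CC(\PP^1)$, so it is rational over this field by the classical criterion of Manin and Iskovskikh. This gives (i).
\end{proof}

\section{An invariant of quantum connections}

\subsection{Formal connections}\label{formal}
Let $\cO$ be a local $\CC$-algebra, for instance a field. A \emph{connection} over $\cO$ is a free $\cO[[z]]$-module $M$ of finite rank, with an operator on $M[z^{-1}]$ that has the form
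$$
D=z\partial_z-z^{-1}U+B_0+zB_1+z^2B_2+\ldots
$$
in a basis of $M$. In this section $U$ and $B_k$ denote matrices over $\cO$. A change of basis by $1+z^kT$, $k\ge1$, replaces $B_{k-1}$ by $B_{k-1}-[U,T]$ and preserves the earlier terms.

Suppose that $U=U'\oplus U''$, where the reductions of $U'$ and $U''$ to the residue field have no common eigenvalue. Then $T\mapsto[U,T]$ is invertible on off-diagonal matrices. Successive changes of basis give the usual splitting of connections $M=M'\oplus M''$.

An $\cO((z))$-linear map that commutes with $D$, between two connections without a common residual eigenvalue, is zero. Indeed, its lowest coefficient intertwines the two matrices $U$. Therefore the splitting is unique, and after inverting $z$ it does not depend on the lattice $M$. It is also preserved by any operator $\partial+A(z)$ that commutes with $D$, where $\partial$ is a derivation of $\cO$, because the off-diagonal parts of such an operator are linear.

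\subsection{Blocks}

\begin{definition}
A \emph{block} of size $n\ge2$ is a connection with a basis $e_1,\ldots,e_n$ in which
$$
U=\lambda+N,\qquad Ne_i=e_{i+1}\ (i<n),\qquad Ne_n=0,\qquad B_0=0,
$$
where $\lambda\in\cO$. For $k\ge1$ we put $a_k=\tr(N^kB_1)$. We also write $D^\lambda=D+\lambda/z$.
\end{definition}

Note that $a_k=0$ for $k\ge n$, and that the matrices commuting with $N$ are the polynomials in $N$.

\begin{lemma}\label{witt}
(1) The elements $a_k$ do not depend on the basis.

(2) Let $\partial+z^{-1}C+A_0+zA_1+\ldots$ commute with $D$. Then $C=\sum_{j\ge0}c_jN^j$ with $c_j\in\cO$, and
$$
\partial a_k=\sum_{j\ge1}(k-j)\,c_j\,a_{k+j-1}.
$$
\end{lemma}

\begin{proof}
(1) A change of basis independent of $z$ preserves the traces. A change by $1+zT_1+z^2T_2+\ldots$ preserves the condition $B_0=0$ only if $[N,T_1]=0$. It then replaces $B_1$ by $B_1+T_1-[N,T_2]$. This does not affect $\tr(N^kB_1)$ for $k\ge1$.

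(2) The coefficients of $z^{-2},z^{-1},z^0,z^1$ in the commutator give
\begin{gather*}
[N,C]=0,\qquad \partial U=C+[N,A_0],\qquad [N,A_1]=[B_1,C],\\
\partial B_1=A_1+[B_1,A_0]-[N,A_2]+[B_2,C].
\end{gather*}
The first equation gives the form of $C$. The second gives $\partial\lambda=c_0$ and $\partial N=C-c_0+[N,A_0]$. The third gives
$$
A_1=-\sum_{j\ge1}c_j\sum_{i=0}^{j-1}N^iB_1N^{j-1-i}+(\text{a polynomial in }N).
$$
In $\partial\tr(N^kB_1)$ the terms with $A_0$ add up to the trace of a commutator, and the terms with $A_2$ and $B_2$ vanish. What remains is
$$
k\tr\bigl(N^{k-1}(C-c_0)B_1\bigr)+\tr(N^kA_1)=\sum_{j\ge1}(k-j)\,c_j\,a_{k+j-1}.\qedhere
$$
\end{proof}

\begin{lemma}\label{exist}
Let $D=z\partial_z-z^{-1}U+\mu$, where $U$ is self-adjoint and $\mu$ is skew-adjoint for a nondegenerate symmetric form. Let $M=M'\oplus M''$ be a splitting as in \ref{formal}. Suppose that $U'-\lambda$ is nilpotent, and that its reduction is a single Jordan block of size $n\ge2$. Then $M'$ is a block over $\cO$. In particular its invariants $a_k$ lie in $\cO$, and they reduce to the invariants of the corresponding block over the residue field.
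\end{lemma}

\begin{proof}
By Nakayama's lemma $N=U'-\lambda$ has a cyclic vector, so it is the Jordan matrix in some basis. The projector $P$ onto the first summand is a polynomial in $U$, hence self-adjoint. After splitting, $M'$ has $B_0=P\mu P$, which is skew-adjoint. So $\tr(N^kB_0)=0$ for all $k\ge0$. For the Jordan matrix these equations define the image of $T\mapsto[N,T]$. Thus a change of basis by $1+zT$ removes $B_0$.
\end{proof}

\subsection{Exponents}\label{exponents}
Let $M$ be a block over $\CC$ of size $n\in\{2,3\}$. Put $f_i=z^{1-i}e_i$, and let $\Lambda\supset M$ be the $\CC[[z]]$-lattice spanned by the $f_i$. The term $z^kB_k$ contributes $z^{k+i-j}(B_k)_{ij}f_i$ to $D^\lambda f_j$. A pole can come only from $(B_1)_{13}=a_2$.

So if $a_2=0$, then $D^\lambda$ preserves $\Lambda$ and acts on $\Lambda/z\Lambda$ by
$$
R=\begin{pmatrix}0&(B_1)_{12}\\-1&-1\end{pmatrix}
\qquad\text{or}\qquad
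R=\begin{pmatrix}0&(B_1)_{12}&(B_2)_{13}\\-1&-1&(B_1)_{23}\\0&-1&-2\end{pmatrix}.
$$
We call the eigenvalues $s_i$ of $R$ the \emph{exponents} of the block. Adding the principal $2\times2$ minors, we find
\begin{equation}\label{a1}
a_1=s_1s_2\quad(n=2),\qquad\quad a_1=s_1s_2+s_1s_3+s_2s_3-2\quad(n=3).
\end{equation}
As for any regular singularity, every other $D^\lambda$-stable lattice gives the same exponents modulo $\ZZ$.

\begin{lemma}\label{ode}
Let $M$ be a block over $\CC$ of size $n\in\{2,3\}$, and let $e\in M$ reduce modulo $z$ to a cyclic vector of $N$. Suppose that
$$
p(D^\lambda)e=zp_1(D^\lambda)e+z^2p_2(D^\lambda)e
$$
for polynomials with $\deg p=n$ and $\deg p_1,\deg p_2\le4$. Then $a_2=0$, and the exponents are the roots of $p$.
\end{lemma}

\begin{proof}
We may assume that $e\equiv e_1$ modulo $z$. Let $n=3$ and give $z,e_1,e_2,e_3$ the weights $3,0,2,4$. The operator $D^\lambda$ lowers weights by at most one. Its part of weight $-1$ is
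$$
e_1\mapsto-z^{-1}e_2,\qquad e_2\mapsto-z^{-1}e_3,\qquad e_3\mapsto a_2ze_1.
$$
If $a_2\ne0$, the left side of the equation has a nonzero term of weight $-3$, while all terms on the right have weight at least $-1$. So $a_2=0$.

Now let $n$ be $2$ or $3$, and reduce the equation modulo $z\Lambda$. We get $p(R)f_1=0$. Since $f_1$ is a cyclic vector of $R$, the polynomial $p$ is proportional to the characteristic polynomial of $R$.
\end{proof}

\subsection{Birational invariance}
Let $X$ be a smooth projective rationally connected threefold. Consider the big quantum product $\star$ on $H^*(X)$, with Novikov variables $q^\beta$ and a formal parameter $\tau=\tau_0+\tau_4+\tau_6$, where $\tau_k\in H^k(X)$. Let $U_X$ be quantum multiplication by the Euler field $c_1(X)+\tau_0-\tau_4-2\tau_6$. Let $\mu$ act on $H^k(X)$ by $(k-3)/2$.

The entries of $U_X$ lie in a domain. Let $\mathbb K_X$ be an algebraic closure of the field that they generate over $\CC$. The \emph{quantum connection} is
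$$
M(X)=H^*(X)\otimes\mathbb K_X[[z]],\qquad D=z\partial_z-z^{-1}U_X+\mu.
$$
For the Poincar\'e pairing, $U_X$ is self-adjoint and $\mu$ is skew-adjoint. The connection splits by parity and by the eigenvalues of $U_X$. The rank of the even summand of an eigenvalue is its \emph{even multiplicity}.

\begin{definition}
Let $n\in\{2,3\}$ and $a\in\CC$. An eigenvalue of $U_X$ has \emph{type} $(n,m,a)$ if its even summand is a block of size $n$ with $a_1=a$ and $a_2=0$, and its odd summand has rank $m$.
\end{definition}

These notions do not change under extensions of the coefficient field. We use the blowup formula in the following form.

\begin{theorem}[Iritani \cite{Ir}]\label{blowup}
Let $X'$ be the blowup of $X$ in a point or in a smooth connected curve $Z$. There are an algebraically closed field $L$, embeddings of $\mathbb K_X$ and $\mathbb K_{X'}$ into $L$ over $\CC$, and a parity preserving isomorphism of connections over $L$
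$$
M(X')\cong M(X)\oplus M_Z.
$$
The two summands have no common eigenvalue. If $Z$ is a point or a rational curve, then $M_Z$ is even of rank two, with distinct eigenvalues. If $Z$ has genus $g\ge1$, then the even part of $M_Z$ is $H^{\rm even}(Z)\otimes L[[z]]$ with
$$
D=z\partial_z-z^{-1}\bigl(\lambda+(2-2g)[\mathrm{pt}]\cup\bigr)+\operatorname{diag}(-\tfrac12,\tfrac12),\qquad\lambda\in L.
$$
\end{theorem}

Iritani's isomorphism is defined over a ring of formal series, after an invertible change of variables. The eigenvalues of different summands are distinct because the coordinates along their unit classes are independent variables. For the passage to fields see \cite{Cai}, \cite[\S2]{CKPZ}, and also \cite{KKPY}.

\begin{proposition}\label{invariant}
Let $X$ and $Y$ be birational smooth projective rationally connected threefolds.

(1) If $U_X$ has an eigenvalue of even multiplicity $k\ge3$, then so does $U_Y$.

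(2) If $U_X$ has an eigenvalue of type $(n,m,a)$ with $(n,a)\ne(2,\frac14)$, then so does $U_Y$.
\end{proposition}

\begin{proof}
By weak factorization \cite{AKMW} and Theorem~\ref{blowup}, it is enough to see that $M_Z$ has no such eigenvalues. Its even part has rank two, and it is a block only if $g\ge2$. In that case $(D^\lambda+\frac12)^2\cdot1=0$. By Lemma~\ref{ode} and \eqref{a1}, we get $a_1=\frac14$.
\end{proof}

\section{The Fano side}

\subsection{Quantum differential equations}
Let $X$ be one of the six threefolds of Picard rank one in Theorem~\ref{main}. Let $q$ be the Novikov variable of a line. The entries of $U_X$ lie in $\CC[q][[\tau]]$, so we may put $q=1$ and $\tau=0$. At this point write $U$ for the even part of $U_X$, and put
$$
\theta=-D-\lambda/z-\tfrac32,
$$
with $\lambda$ taken from Table~\ref{equations}. The two sides of the equation in that table agree when applied to the unit class $1\in H^0(X)$.

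\begin{table}[h]
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|c|c|}
\hline
$X$&$\lambda$&Equation\\
\hline\hline
$V_2$&$-120$&$z\theta^4=24(2\theta+1)(6\theta+1)(6\theta+5)$\\ \hline
$V_4$&$-24$&$z\theta^4=8(2\theta+1)(4\theta+1)(4\theta+3)$\\ \hline
$V_6$&$-12$&$z\theta^4=6(2\theta+1)(3\theta+1)(3\theta+2)$\\ \hline
$V_{10}$&$-6$&$z^2\theta^4-2z(2\theta+1)(11\theta^2+11\theta+3)=4(2\theta+1)(2\theta+3)$\\ \hline
$B_1$&$0$&$z^2\theta^4=192(3\theta+1)(3\theta+5)$\\ \hline
$B_2$&$0$&$z^2\theta^4=64(2\theta+1)(2\theta+3)$\\ \hline
\end{tabular}
\medskip
\caption{Quantum differential equations.}\label{equations}
\end{table}

These are the known quantum differential equations of the six families, see \cite{Gi}, \cite{Pz} and \cite{Go}. They hold for every smooth member, since Gromov--Witten invariants are deformation invariant. All rows but $V_{10}$ are the hypergeometric equations of weighted complete intersections. The row $V_{10}$ is obtained from the matrix of $U$ in the basis $1,c_1,c_1^2,c_1^3$, computed in \cite{Pz}:
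$$
\begin{pmatrix}0&156&3600&33120\\1&10&380&3600\\0&1&10&156\\0&0&1&0\end{pmatrix}.
$$

In every case $1$ is a cyclic vector of $U$, because $c_1\star c_1^i$ equals $c_1^{i+1}$ plus terms of lower degree. The operator $z^k\theta^k$ reduces to $(U-\lambda)^k$ modulo $z$. Hence the characteristic polynomials of $U-\lambda$ are, row by row,
\begin{gather*}
x^3(x-1728),\qquad x^3(x-256),\qquad x^3(x-108),\\
x^2(x^2-44x-16),\qquad x^2(x^2-1728),\qquad x^2(x^2-256).
\end{gather*}
So $\lambda$ has a single Jordan block, of size $n=3$ or $n=2$, and the other eigenvalues are simple.

By Lemma~\ref{exist} the summand of $\lambda$ is a block. Apply Lemma~\ref{ode} to the projection of $1$ to it. We get $a_2=0$, and each factor $\theta+\alpha$ on the right side of the equation gives an exponent $\alpha-\frac32$. Formula \eqref{a1} then gives the values $a=a_1$ in Table~\ref{types}. The Betti numbers there are taken from \cite{IP}.

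\begin{table}[h]
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|c|c|c|c|}
\hline
$X$&$n$&$b_3(X)$&Exponents&$a$\\
\hline\hline
$V_2$&$3$&$104$&$-4/3,\ -1,\ -2/3$&$8/9$\\ \hline
$V_4$&$3$&$60$&$-5/4,\ -1,\ -3/4$&$15/16$\\ \hline
$V_6$&$3$&$40$&$-7/6,\ -1,\ -5/6$&$35/36$\\ \hline
$V_{10}$&$2$&$20$&$-1,\ 0$&$0$\\ \hline
$B_1$&$2$&$42$&$-7/6,\ 1/6$&$-7/36$\\ \hline
$B_2$&$2$&$20$&$-1,\ 0$&$0$\\ \hline
\end{tabular}
\medskip
\caption{The multiple eigenvalue.}\label{types}
\end{table}

\subsection{Passing to the generic parameter}

\begin{proposition}\label{fano}
For $X$ as in Table~\ref{types}, the operator $U_X$ has an eigenvalue of type $(n,b_3(X),a)$. All its other eigenvalues have even multiplicity one.
\end{proposition}

\begin{proof}
Embed $\CC[q][[\tau]]$ into $\cO=\CC[[q-1,\tau]]$. The quantum connection is flat. That is, if $\partial$ is $q\partial_q$ or the derivative in a coordinate of $\tau$, then $D$ commutes with $\partial+z^{-1}C$, where $C$ is quantum multiplication by the corresponding class. We use twice that a proper ideal of $\cO$ stable under all these derivations is zero.

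\smallskip
{\bf Step 1. The eigenvalue does not split.}
By Hensel's lemma and \ref{formal}, the even connection over $\cO$ splits into summands of rank one and a summand $M'$ of rank $n$. On $M'$ write the connection with coefficients $U',B_0,\ldots$, and the commuting operator as $\partial+z^{-1}C'+A_0+\ldots$. Then
$$
[U',C']=0,\qquad\partial U'=C'+[U',A_0]-[B_0,C'].
$$
Put $N=U'-\frac1n\tr U'$ and $p_k=\tr N^k$, so that $p_1=0$. The matrix $N$ has a cyclic vector, since its reduction does. Hence $C'=\sum c_jN^j$ with $c_j\in\cO$. For $k\ge2$ we obtain
$$
\partial p_k=k\tr\Bigl(N^{k-1}\bigl(C'-\tfrac1n\tr C'\bigr)\Bigr)=k\sum_{j\ge1}c_j\Bigl(p_{k+j-1}-\tfrac1n\,p_jp_{k-1}\Bigr).
$$
So the ideal generated by the $p_k$, $k\ge1$, is stable under the derivations. It is proper, because $N$ is nilpotent at the closed point. Hence it is zero and $N$ is nilpotent. By Lemma~\ref{exist}, $M'$ is a block over $\cO$.

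\smallskip
{\bf Step 2. The invariants are constant.}
If $n=2$, Lemma~\ref{witt} gives $\partial a_1=0$. If $n=3$, it gives $\partial a_2=c_1a_2$ and $\partial a_1=-c_2a_2$. Since $a_2$ vanishes at the closed point, the ideal $(a_2)$ is zero. In both cases $a_1$ is the constant $a$ of Table~\ref{types}.

\smallskip
{\bf Step 3. The odd part.}
Work over $\mathbb K_X$. The eigenvalues give idempotents of the even quantum cohomology, and these split $H^3(X)$ into mutually orthogonal parts. Let $\epsilon$ be the idempotent of an eigenvalue of even multiplicity one. If $\epsilon\star H^3(X)\ne0$, it contains $u,v$ with nonzero Poincar\'e pairing. Then $u\star v$ is a nonzero multiple of $\epsilon$. But $(u\star v)^{\star2}=0$, as $u$ and $v$ are odd. This is a contradiction, so all of $H^3(X)$ belongs to the multiple eigenvalue.
\end{proof}

\section{The conic bundle side}

\subsection{The results of Cavenaghi--Katzarkov--Pomerleano--Zhang}
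We need two statements from \cite{CKPZ}. The first is Theorem B of that paper. The second is the case $S=\PP^2$ of its Lemma 3.2 and Proposition 3.3.

\begin{theorem}[\cite{CKPZ}]\label{ckpz}
Let $Y\to S$ be a standard conic bundle over a rational surface, with $2K_S+\Delta$ nef.

(1) The operator $U_Y$ has an eigenvalue of even multiplicity exactly $\rho(S)+2$.

(2) Let $S=\PP^2$ and $\deg\Delta=d$, and let $h\in H^2(Y)$ be the pullback of the class of a line. Then $H^{\rm even}(Y)$ is a free $\CC[h]/(h^3)$-module with a basis $1,y$, where $c_1(Y)=y+(3-\frac d4)h$. Put $\tau=0$, and put $q^\beta=0$ for all classes $\beta$ not contracted in $S$. Then the quantum product becomes $\CC[h]/(h^3)$-bilinear, and
$$
y\star y=4q^2+dq\,h+\gamma h^2.
$$
Here $\gamma$ is a rational number and $q$ is the Novikov variable of a line in a singular fiber.
\end{theorem}

Our class $y$ is $2x$ in the notation of \cite{CKPZ}.

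\subsection{Integrality}

\begin{proposition}\label{integral}
Let $Y\to\PP^2$ be a standard conic bundle with discriminant of degree $d\ge7$. If $U_Y$ has an eigenvalue of type $(3,m,a)$, then $a\in\ZZ$.
\end{proposition}

\begin{proof}
We work with even cohomology, which has rank $6$. Make the substitution of Theorem~\ref{ckpz}(2), and then put $q=1$. This is a homomorphism to $\CC$ from the $\CC$-algebra generated by the entries of the even part of $U_Y$. By Chevalley's theorem it extends to a valuation ring $\cO$ of $\mathbb K_Y$ with residue field $\CC$. All eigenvalues lie in $\cO$.

The reduction $\overline U$ of $U_Y$ is multiplication by $y+(3-\frac d4)h$ in
$$
\CC[h,y]/(h^3,\ y^2-4-dh-\gamma h^2).
$$
This algebra is a product of two copies of $\CC[h]/(h^3)$, in which $y=\pm(2+\frac d4h+\ldots)$. In these copies $\overline U$ is multiplication by
$$
2+3h+\ldots\qquad\text{and}\qquad-2+(3-\tfrac d2)h+\ldots
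$$
Since $d\ne6$, each of the eigenvalues $\pm2$ has a single Jordan block of size three.

The given eigenvalue of $U_Y$ has even multiplicity three. So it reduces to one of the values $\lambda=\pm2$, and the three remaining roots reduce to $-\lambda$. Lemma~\ref{exist} applies over $\cO$. It shows that the summand of $\lambda$ in the reduced connection
$$
\overline D=z\partial_z-z^{-1}\overline U+\mu
$$
is a block with $a_1=a$ and $a_2=0$. By \eqref{a1} it remains to prove that its exponents are integers.

We compute them in a different lattice. Multiplication by $\varepsilon=h/z$ commutes with $\overline D$, because $[\mu,h]=h$. Let $\Lambda'$ be the free $(\CC[\varepsilon]/(\varepsilon^3))[[z]]$-module with basis $1,y$. In this basis
$$
\overline D=z\partial_z-z^{-1}\begin{pmatrix}0&4\\1&0\end{pmatrix}
-\begin{pmatrix}\frac32&d\varepsilon\\0&\frac12\end{pmatrix}
-\Bigl(3-\frac d4\Bigr)\varepsilon
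-z\begin{pmatrix}0&\gamma\varepsilon^2\\0&0\end{pmatrix}.
$$
The leading matrix is now semisimple. Its projectors for the eigenvalues $\pm2$ are
$$
\frac12\begin{pmatrix}1&\pm2\\\pm\frac12&1\end{pmatrix}.
$$
Split $\Lambda'$ as in \ref{formal}. The summand of $\lambda=\pm2$ is a lattice in the same $\CC((z))$-space as our block, and it is stable under $\overline D+\lambda/z$. The residue is the corresponding diagonal part of the constant term of $\overline D$. It equals
$$
-1-\Bigl(3-\frac d4\pm\frac d4\Bigr)\varepsilon.
$$
Its only eigenvalue is $-1$. By \ref{exponents}, the exponents of the block are integers.
\end{proof}

\section{The classification}

\subsection{Proof of Theorem~\ref{main}}
Let $X$ be one of the six threefolds in Table~\ref{types}. By Proposition~\ref{fano}, $U_X$ has an eigenvalue of type $(n,b_3(X),a)$, and the table shows that $(n,a)\ne(2,\frac14)$. By Proposition~\ref{invariant}(2), every smooth projective threefold $Y$ birational to $X$ has an eigenvalue of the same type. The odd cohomology of $Y$ is $H^3(Y)$, so
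\begin{equation}\label{bound}
b_3(Y)\ge b_3(X)\ge20.
\end{equation}

Suppose that $X$ is birational to a conic bundle. Inequality \eqref{bound} excludes cases (i) and (ii) of Lemma~\ref{three}. So $X$ is birational to a standard conic bundle $Y\to S$ with $2K_S+\Delta$ nef.

By Theorem~\ref{ckpz}(1) and Proposition~\ref{invariant}(1), $U_X$ has an eigenvalue of even multiplicity $\rho(S)+2\ge3$. For $V_{10}$, $B_1$ and $B_2$ this contradicts Proposition~\ref{fano}. For $V_2$, $V_4$ and $V_6$ it gives $\rho(S)=1$, so $S=\PP^2$. By \eqref{b3} and \eqref{bound} we have $d\ge7$. Then Proposition~\ref{integral} gives $a\in\ZZ$, whereas $a$ is $8/9$, $15/16$ or $35/36$. Thus none of the six threefolds, and none of their blowups, is birational to a conic bundle.

The converse follows from classical results, for which we refer to \cite{IP}. The threefolds $\PP^3$, the quadric, $B_4$, $B_5$, $V_{12}$, $V_{16}$, $V_{18}$ and $V_{22}$ are rational. The cubic $B_3$ and the intersection of three quadrics $V_8$ are birational to conic bundles over $\PP^2$, and $V_{14}$ is birational to a cubic. This exhausts Picard rank one.

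By Mori and Mukai \cite{MM}, a Fano threefold with $\rho\ge2$ is a conic bundle or the blowup of a smooth Fano threefold in a curve. In their list, the only threefolds obtained by such blowups from those in Table~\ref{types} are Nos.\ 1 and 3 of Picard rank two. These are the two blowups named in the theorem. \qed

\subsection{Proof of Corollary~\ref{cor}}
(1) For a smooth quartic this is Theorem~\ref{main}. Suppose that the quartic has a singular point. Over a general line through it the covering has the form $w^2=u^2g(u)$ with $\deg g\le2$, so all its components are rational. The Stein factorization of the projection from this point is a fibration into rational curves.

(2) Let $F$ be the generic fiber of a del Pezzo fibration over $\PP^1$. Its $\CC(\PP^1)$-points are Zariski dense. If $K_F^2\ge5$, then $F$ is rational over $\CC(\PP^1)$. If $K_F^2=4$, then the blowup of a general rational point is a cubic surface with a line, and so it has a conic bundle structure. Both cases contradict Theorem~\ref{main}, as does a Mori fiber space over a surface. \qed

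\subsection{Concluding remarks}

\begin{remark}
Two classical birational maps give a check on the normalizations. The equation of $B_4$ is $z^2\theta^4=64(\theta+1)^2$, so $a=\frac14$. This is the value for a curve, as it must be for a rational threefold. The equation of $V_8$ is $z\theta^4=8(2\theta+1)^3$, so $a=1$. This agrees with Proposition~\ref{integral}, as $V_8$ is birational to a conic bundle with a plane septic discriminant.
\end{remark}

\begin{remark}
The invariant used here belongs to the quantum connection. We do not recover it from the derived category, so the categorical part of the program of \cite{IKP} is not settled here. We also leave two geometric questions open.

\medskip
{\bf Question 1.} Can a factorial nodal degeneration of $V_6$ or $B_1$ be birational to a conic bundle? For $B_2$ one node is enough, by Corollary~\ref{cor}.

\medskip
{\bf Question 2.} Can a smooth $B_2$ or $V_{10}$ be birational to a Mori fibration into del Pezzo surfaces of degree one?
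\end{remark}

\end{document}
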